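\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,booktabs,enumerate,hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\HH}{\mathbb H}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\EP}{\mathrm{EP}}
\newcommand{\Nrd}{\mathrm{Nrd}}
\newcommand{\n}{\mathfrak n}
\newcommand{\bs}{\backslash}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{note}{Note}
\theoremstyle{definition}
\newtheorem*{dfn}{Definition}

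\title[Spectral Gaps of Odd-Dimensional Hyperbolic Manifolds]{Spectral Gaps of Odd-Dimensional Hyperbolic Manifolds through the Stable Trace Formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bergeron and Clozel proved that congruence hyperbolic $n$-manifolds with $n \geq 4$, apart from the trialitarian ones, have first Laplace eigenvalue at least $n-2$. This value is attained. We show that in odd dimensions the gap can nevertheless be almost doubled: for every odd $n \geq 7$ there are closed hyperbolic $n$-manifolds of arbitrarily large injectivity radius with $\lambda_1 = 2n-6$. In dimension $5$ we get $\lambda_1 > 15/4$, where no asymptotic bound can exceed $4$. For $n \geq 8$, we determine the largest gap that occurs in the principal congruence towers of each closed arithmetic commensurability class.

The method is to fix the level at finitely many places so that it contains an anisotropic form of $\SO_6$, and to show with the stable trace formula that this removes the parameters responsible for the eigenvalue $n-2$.
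\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Context}
For a closed hyperbolic $n$-manifold $M$, let $\lambda_1(M)$ be the smallest positive eigenvalue of the Laplacian on functions. Define
\[
\Lambda_n = \limsup_{\vol(M) \to \infty} \lambda_1(M).
\]
This measures how well a large hyperbolic manifold can expand. Cheng's comparison theorem \cite{Che75} gives $\Lambda_n \leq (n-1)^2/4$, the bottom of the spectrum of $\HH^n$. Equality for $n=2$ was a question of Buser, answered by Hide and Magee \cite{HM23}. Finding $\Lambda_n$ in higher dimensions is part of Sarnak's problem of describing the ``bass note spectrum'' of a geometry \cite{Sar23}.

For $n \geq 4$, the best lower bounds that we know of come from congruence subgroups. The bound $(2n-3)/4$ was proved in increasing generality in \cite{EGM90}, \cite{CLPS91}, and \cite{BS91}. Bergeron and Clozel \cite{BC13} raised it to $n-2$ using Arthur's classification. Since Burger, Li, and Sarnak \cite{BLS92} had already found the eigenvalue $n-2$ in the automorphic spectrum, no better bound holds for all congruence subgroups at once. The probabilistic methods of \cite{MT23} reach $(n-1)^2/4$, but for flat unitary bundles instead of for functions.

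Bounding $\Lambda_n$ only needs one good family, so it is natural to ask which congruence towers have the largest gap and how large that gap is. Theorem \ref{main} answers this for principal congruence towers when $n \geq 8$, and also for $n = 4,6$. The answer is $n-2$ when $n$ is even and $2n-6$ when $n$ is odd. The effect on $\Lambda_n$ is as follows:
\begin{center}
\begin{tabular}{cccc}
\toprule
$n$ & lower bound from \cite{BC13} & lower bound here & upper bound \\
\midrule
$5$ & $3$ & $15/4$ & $4$ \\
$7$ & $5$ & $8$ & $9$ \\
$9$ & $7$ & $12$ & $16$ \\
odd, $\geq 7$ & $n-2$ & $2n-6$ & $(n-1)^2/4$ \\
\bottomrule
\end{tabular}
\end{center}
We also find that the Ramanujan conjecture for $\GL_4/\Q$ implies $\Lambda_5 = 4$. We do not determine any $\Lambda_n$ unconditionally, and our optimality statement is only about principal congruence towers.

Several ingredients have earlier sources. Using a division algebra at one finite place to suppress non-tempered representations goes back at least to Clozel's work on Kottwitz's varieties \cite{Clo93}. Euler-Poincar\'e functions at finite places, and their use to remove endoscopic terms, are due to Kottwitz \cite{Kot88} and were developed by Labesse \cite{Lab99}. Kret and Shin \cite{KS24} use a Steinberg component to control Arthur parameters of even orthogonal groups, much as we do in lemma \ref{survive}. Section \ref{higher} adapts the restriction principle of Burger and Sarnak \cite{BS91}; see \cite{CU04} for a version that includes finite places. The upper bound in section \ref{upper} is a concrete form of the induction principle of \cite{BLS92}.

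\subsection{Summary}
\subsubsection{The work of Bergeron and Clozel}
Up to a short interval just below $(n-1)^2/4$, the main result of \cite{BC13} says that the small eigenvalues of a congruence manifold are among the numbers
\[
j(n-1-j), \qquad 0 \leq j < (n-1)/2.
\]
The first two positive ones are $n-2$ and $2n-6$. A totally geodesic submanifold of codimension $j$ forces the $j$th one to appear high in a tower.

Arithmetic lattices defined by quadratic forms contain hypersurfaces, so they cannot avoid $n-2$. In odd dimensions there is a second type of lattice, defined by skew-Hermitian forms over a quaternion algebra $B$. There, the evident submanifolds have even codimension. This alone excludes nothing, since non-tempered representations can exist without a geometric source.

\subsubsection{The improvement}
We show that for lattices of the second type, the eigenvalue $n-2$ can be removed by a condition on the level at the finitely many places where $B$ ramifies. The level everywhere else is arbitrary. The steps are:
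\begin{enumerate}
\item
Find a subgroup $H$ that is $\SO(5,1)$ at the distinguished real place and compact wherever $B$ ramifies. This is possible because $D_3 = A_3$.
\item
Apply the stable trace formula for $H$ with a constant test function at the compact places. The endoscopic terms vanish, and the only parameters left are generic or belong to characters. This gives the gap $15/4$ in dimension $5$.
\item
Restrict an eigenfunction in dimension $n$ to Hecke translates of the $H$-orbit, without changing the level at the ramified places. This gives $\lambda_1 \geq (6n-15)/4$.
\item
Since $(6n-15)/4 > n-2$, the list of possible eigenvalues forces $\lambda_1 \geq 2n-6$.
\item
Use a submanifold of codimension $2$ to see that equality eventually holds.
\end{enumerate}

Steps (2) and (4) rely on \cite{Art13}. The results left open in that book are supplied by the preprints \cite{AGIKMS24} and \cite{HD26}. In section \ref{second} we give a second proof of step (2) for one group over $\Q$ that does not use \cite{Art13}. In particular, the bound $\Lambda_n \geq (6n-15)/4$ for odd $n \geq 5$ is independent of the endoscopic classification.

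\subsection{Notational Conventions}\hfill

\noindent Fields
\begin{itemize}
\item
$F$ is a totally real number field with adeles $\A$ and finite adeles $\A^\infty$.
\item
$v_0$ is a distinguished real place of $F$.
\item
$\n$ is a non-zero ideal of $\mathcal O_F$.
\item
$[H] = H(F) \bs H(\A)$ for $H$ anisotropic over $F$. It has its invariant probability measure.
\end{itemize}
\noindent Spherical functions
\begin{itemize}
\item
$\rho = (n-1)/2$. We write Laplace eigenvalues in dimension $n$ as $\rho^2 - \nu^2$ with $\nu \in i\R_{\geq 0} \cup [0,\rho]$ and call $\nu$ the \emph{parameter}.
\item
$a_t \in \SO(n,1)^0$ is translation by $t$ along a geodesic through the base point.
\item
$\Phi^n_\nu(t)$ is the spherical function of parameter $\nu$ evaluated at $a_t$. If $\varphi$ is an eigenfunction of parameter $\nu$, lifted to the frame bundle, then $\langle a_t \varphi, \varphi \rangle = \Phi^n_\nu(t) \|\varphi\|^2$.
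\item
We use two standard facts: $|\Phi^n_\nu| \leq \Phi^n_{\nu'}$ when $|\re \nu| \leq \nu'$, and $\Phi^n_\nu(t) \asymp e^{(\nu-\rho)t}$ as $t \to \infty$ for fixed real $\nu > 0$.
\end{itemize}

\section{Lattice Background}
\subsection{The Two Types}\label{types}
Let $n \geq 4$. We consider groups $G = \SO(V)$ over $F$ for $V$ one of the following:
\begin{itemize}
\item
\emph{First type:} a non-degenerate quadratic space of dimension $n+1$ over $F$.
\item
\emph{Second type:} a non-degenerate skew-Hermitian space of rank $m = (n+1)/2$ over a quaternion division algebra $B/F$ that is split at every real place.
\end{itemize}
For the second type, $\SO(V)$ is the group of isometries of reduced norm $1$. Where $B$ splits, Morita equivalence turns $V_v$ into a quadratic space of dimension $2m$, well-defined up to scaling. Free submodules of rank $r$ then correspond to subspaces of dimension $2r$. In both cases we require signature $(n,1)$ at $v_0$ and definiteness at the other real places.

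For $n \neq 7$, these groups give all commensurability classes of arithmetic lattices in $\SO(n,1)$ (see \cite{LM93}). For $n=7$ there are also trialitarian classes, which we do not treat.

A group of the second type is always anisotropic over $F$, since an isotropic $B$-line would give an isotropic plane at $v_0$. For the first type we assume that $G$ is anisotropic. All our lattices are therefore cocompact.

For the second type, let $S$ be the set of places where $B$ ramifies. It is non-empty and consists of finite places.

\subsection{Congruence Towers}
Let $K = \prod_v K_v$ be a compact open subgroup of $G(\A^\infty)$ and set
\[
\Gamma_K = G(F) \cap K \cap G(F_{v_0})^0.
\]
Write $\lambda_1(\Gamma_K)$ for the first positive eigenvalue of the closed orbifold $\Gamma_K \bs \HH^n$. Choose an $\mathcal O_F$-lattice $L \subset V$ stable under $K$. Let $K(\n)$ be the subgroup acting trivially on $L/\n L$, and put $\Gamma_K(\n) = \Gamma_{K(\n)}$. We call the family of the $\Gamma_K(\n)$ a \emph{principal congruence tower}.

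Only finitely many conjugacy classes of $\Gamma_K$ move some point by less than a given distance, and each non-trivial class meets only finitely many $\Gamma_K(\n)$. So $\Gamma_K(\n) \bs \HH^n$ is a manifold for all but finitely many $\n$, and its injectivity radius goes to infinity with the norm of $\n$.

\subsection{The Known Spectrum}
\begin{thm}[Bergeron-Clozel \cite{BC13}]\label{BC}
There is $\theta < 1/2$, depending only on $n$, such that the following holds for all $G$ and $K$ as above. Every parameter $\nu$ in the spectrum of $\Gamma_K \bs \HH^n$ either satisfies $\re \nu \leq \theta$ or equals $\rho - j$ for an integer $0 \leq j < \rho$.
\end{thm}
The parameter $\rho - j$ gives the eigenvalue $j(n-1-j)$.

\section{Endoscopy Background}
In this section, $H$ is an anisotropic inner form over $F$ of a quasisplit special orthogonal group $H^*$ in six variables. Its dual group is $\SO_6(\C)$, so Satake parameters for $H$ give conjugacy classes in $\GL_6(\C)$.

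\subsection{The Global Formula}
Let $c = (c_v)$ be a family of semisimple classes in $\GL_6(\C)$ defined at almost all places. Let $L^2_c$ be the part of $L^2([H])$ spanned by the representations that have real Archimedean infinitesimal character and whose Satake parameters map to $c$. This is the part with $t=0$ in Arthur's notation.

A \emph{global parameter} is a self-dual formal sum
\[
\psi = \mu_1[d_1] \boxplus \cdots \boxplus \mu_r[d_r], \qquad \sum_i k_i d_i = 6,
\]
with $\mu_i$ a unitary cuspidal representation of $\GL_{k_i}(\A)$. We identify it with the isobaric sum of the $\mu_i |\det|^{(d_i+1)/2 - j}$ for $1 \leq j \leq d_i$. It is \emph{generic} if every $d_i$ is $1$. A factorizable function on $H^*(\A)$ is \emph{symmetric} if each factor is fixed by the outer automorphism coming from the full orthogonal group.

\begin{thm}[{\cite[lem 3.3.1, cor 3.4.3, thm 4.1.2]{Art13}}]\label{stf}
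Let $f$ be a factorizable function in the Hecke algebra of $H(\A)$.
\begin{enumerate}[(a)]
\item
We have
\[
\tr(f \mid L^2_c) = S^{H^*}_c(f^*) + \sum_{H' \neq H^*} \iota(H,H') S^{H'}_c(f').
\]
Here $H'$ runs over the proper elliptic endoscopic data of $H$, the functions $f^*$ and $f'$ are transfers of $f$, and the $S_c$ are stable distributions.
\item
Suppose that $f^*$ is symmetric. Then $S^{H^*}_c(f^*) = 0$ unless $c$ is the family of Satake parameters of a global parameter $\psi$ for $H^*$. In that case
\[
S^{H^*}_c(f^*) = a_\psi \prod_v f^*_v(\psi_v)
\]
for a constant $a_\psi$ and stable local distributions $f_v^* \mapsto f^*_v(\psi_v)$.
\end{enumerate}
\end{thm}

\subsection{Local Facts}\label{localfacts}
For a local Langlands parameter $\phi$ of $H^*$, let $\Theta_\phi$ be the stable standard character. We need the following.
\begin{enumerate}[(L1)]
\item
The distribution $f_v^*(\psi_v)$ is a finite linear combination of the $\Theta_\phi(f_v^*)$. As a representation of $\GL_6(F_v)$, each $\phi$ that appears has the same infinitesimal character as $\psi_v$ if $v$ is real, and the same cuspidal support if $v$ is finite. If $\psi$ is generic, only $\phi = \psi_v$ appears. This is the construction in \cite[\S2.2]{Art13}.
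\item
At a finite place, $\Theta_\phi$ is either properly induced or a sum of discrete series characters. If $H^*$ is split there, its Steinberg representation has parameter $\St_5 \boxplus 1$.
\item
At a finite place, Kottwitz's Euler-Poincar\'e function $f_\EP$ on $H^*(F_v)$ has orbital integral $\vol(T(F_v))^{-1}$ at a strongly regular element with anisotropic centralizer $T$, and $0$ at the other strongly regular elements. Its trace vanishes on properly induced representations and on every irreducible unitary representation except the trivial and Steinberg ones \cite[thms 2 and 2$'$]{Kot88}.
\item
At a real place, $\Theta_\phi(f^*_v)$ is a constant times the sum of the traces of $f_v$ on the standard representations of $H(F_v)$ with parameter $\phi$. It is $0$ if there are none \cite{She79}.
\item
A local component of a unitary cuspidal representation of $\GL_k$ is irreducibly induced from a tensor product of twists $\delta_j |\det|^{s_j}$ of unitary discrete series, with $s_j$ real and $|s_j| < 1/2$ (see \cite[appendix]{RS96}).
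\end{enumerate}

\section{Dimension Five}\label{five}
Let $W$ be a space of the second type of rank $3$ such that $W_v$ is anisotropic for every $v \in S$. Let $H = \SO(W)$. Then $H(F_{v_0}) = \SO(5,1)$, and $H(F_v)$ is compact at the other real places and on $S$. A simple anisotropic $p$-adic group is an inner form of type $A$, so $H^*$ is split on $S$.

Let $U = \prod_v U_v \subset H(\A^\infty)$ be compact open with $U_v = H(F_v)$ for all $v \in S$. Put
\[
X_U = H(F) \bs H(\A) / U_\infty U, \qquad U_\infty = \SO(5) \times \prod_{v | \infty,\, v \neq v_0} H(F_v).
\]
This is a finite union of closed hyperbolic $5$-orbifolds.

\subsection{Transfer of the Constant Function}
The following computation is standard (compare \cite{Kot88} and \cite{Lab99}).
\begin{lem}\label{constant}
Let $v \in S$ and let $f_v$ be the constant function of integral $1$ on $H(F_v)$. Its transfer to every proper endoscopic group can be taken to be $0$. Its transfer to $H^*$ can be taken to be a multiple of $f_\EP$.
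\end{lem}

\begin{proof}
Let $\gamma \in H(F_v)$ be strongly regular. Its centralizer $T$ is anisotropic and $O_\gamma(f_v) = \vol(T(F_v))^{-1}$. The conjugacy classes in the stable class of $\gamma$ are indexed by
\[
\mathfrak D = \ker(H^1(F_v,T) \to H^1(F_v,H)).
\]
Since $v$ is finite and $T$ is anisotropic, this is a finite group with dual $\wh T^{\Gal}/Z(\wh H)^{\Gal}$ \cite{Kot86}. All of these classes have the same orbital integral. The $\kappa$-orbital integral of $f_v$ is therefore a multiple of $\sum_{x \in \mathfrak D} \kappa(x)$.

For a proper endoscopic datum, $\kappa$ is given by a non-central element of $\wh H$, so this sum is $0$. For $\kappa = 1$ we get $|\mathfrak D| \vol(T(F_v))^{-1}$. The order of $\mathfrak D$ is the same for $H$ and $H^*$, and the maximal tori of $H^*$ that transfer to $H$ are exactly the anisotropic ones. By (L3), these are the stable orbital integrals of $f_\EP$.
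\end{proof}

\subsection{The Parameters That Survive}
\begin{lem}\label{survive}
Let $\psi$ be a global parameter with $f_\EP(\psi_v) \neq 0$ for some $v \in S$. Then either $\psi$ is generic, or $\psi = \chi[5] \boxplus \chi'$ for characters with $\chi^2 = \chi'^2 = 1$.
\end{lem}

\begin{proof}
By (L1), (L2), and (L3), $\psi_v$ has the same cuspidal support as $\St_5 \boxplus 1$. The real exponents in this support are $\pm 2, \pm 1, 0, 0$.

By (L5), the exponents in the cuspidal support of $\mu_{i,v}$ are less than $k_i/2$ in absolute value. Those of $\mu_{i,v}[d_i]$ are then less than $(k_i + d_i - 1)/2$. The summand that contributes the exponent $2$ must therefore have $k_i + d_i \geq 6$. Since $k_i d_i \leq 6$,
\[
(k_i,d_i) \in \{(6,1), (5,1), (1,5), (1,6)\}.
\]
The last case would produce the exponent $5/2$. In the first two, $\psi$ is generic. In the third, $\psi = \chi[5] \boxplus \chi'$, and self-duality forces $\chi^2 = \chi'^2 = 1$.
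\end{proof}

\begin{note}
The shape that matters here is $\chi[3] \boxplus \mu$ with $\mu$ on $\GL_3$. It is the one that would give $\nu = 1$, and so the eigenvalue $n - 2 = 3$.
\end{note}

\subsection{The Gap}
\begin{prop}\label{gapfive}
Every parameter in the spectrum of $X_U$ satisfies $\nu = 2$ or $\re \nu < 1/2$. Equivalently, every positive eigenvalue is greater than $15/4$.
\end{prop}

\begin{proof}
\underline{The test function:} For finite $v \notin S$, the space $W_v$ is a quadratic space. Conjugation by a reflection $r_v$ then induces the outer automorphism of $H$. For almost all $v$, we can choose $r_v$ to normalize $U_v$. At the remaining $v \notin S$, replace $U_v$ by $U_v \cap r_v U_v r_v^{-1}$. This can only enlarge the spectrum.

Let $h$ be a smooth, compactly supported, $\SO(5)$-biinvariant function on $\SO(5,1)^0$, with spherical transform $\wh h$. Set $f_{v_0} = h$. At every other place, let $f_v$ be the indicator function of the corresponding factor of $U_\infty U$, normalized to have integral $1$. Then
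\begin{equation}\label{left}
\tr(f \mid L^2_c) = \sum_{0 \leq \nu \leq 2} m_c(\nu) \wh h(\nu),
\end{equation}
where $m_c(\nu)$ is the multiplicity of $\nu$ in $L^2_c \cap L^2(X_U)$. The sum is finite. Every real parameter of $X_U$ has $m_c(\nu) > 0$ for some $c$. Fix such a $c$.

\underline{Stabilization:} Outside $S$, each $f_v$ is invariant under conjugation by a reflection. On $S$ we use lemma \ref{constant}. In both cases the stable orbital integrals of $f^*_v$ are invariant under the outer automorphism, so we may average and take $f^*$ symmetric. Theorem \ref{stf} and lemma \ref{constant} then give a global parameter $\psi$ with
\begin{equation}\label{right}
\tr(f \mid L^2_c) = a \cdot h^*(\psi_{v_0}),
\end{equation}
where $a$ does not depend on $h$. Since \eqref{left} is not identically zero, $a \neq 0$. In particular $f_\EP(\psi_v) \neq 0$ on $S$, so lemma \ref{survive} applies.

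\underline{The place $v_0$:} The group $\SO(5,1)$ has no discrete series. Its standard representations are the principal series induced from representations $\mathrm{sgn}^e|\cdot|^\nu \otimes \sigma$ of $\GL_1(\R) \times \SO(4)$. The trace of $h$ on one of these is $\wh h(\nu)$ if $\sigma$ is trivial and $0$ otherwise. When $\sigma$ is trivial, the corresponding six-dimensional Langlands parameter contains the characters $\mathrm{sgn}^e|\cdot|^{\pm \nu}$ and has infinitesimal character $(\pm \nu, \pm 1, 0, 0)$.

If $\psi$ is generic, then (L1), (L4), and (L5) show that \eqref{right} is a multiple of $\wh h(\nu)$ for a single $\nu$ with $|\re \nu| < 1/2$. If $\psi = \chi[5] \boxplus \chi'$, then $\psi_{v_0}$ has infinitesimal character $(\pm 2, \pm 1, 0, 0)$. By (L1) and (L4), \eqref{right} is then a multiple of $\wh h(2)$.

The functionals $h \mapsto \wh h(\nu)$ are linearly independent for distinct values of $\nu^2$. Comparing with \eqref{left} finishes the proof.
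\end{proof}

\subsection{A Second Proof over \texorpdfstring{$\Q$}{Q}}\label{second}
Let $D$ be the central division algebra of degree $4$ over $\Q$ with invariants $1/4$, $1/4$, and $1/2$ at $2$, $3$, and $\infty$. The isomorphism $A_3 = D_3$ identifies $\SL_1(D)$ with $\Spin(W)$ for a rank $3$ skew-Hermitian space $W$ over the quaternion algebra of Brauer class $2[D]$ \cite[\S15.D]{KMRT98}. So $S = \{2,3\}$. The group $\SL_1(D)$ is compact at $2$ and $3$ and is $\Spin(5,1)$ over $\R$. This $W$ therefore satisfies the assumptions of this section.

\begin{prop}\label{overQ}
For this $W$, proposition \ref{gapfive} can be proved without \cite{Art13}. Furthermore, if unitary cuspidal representations of $\GL_4/\Q$ are tempered at infinity, then every positive eigenvalue of $X_U$ is at least $4$.
\end{prop}

\begin{proof}
Suppose that a parameter $0 < \nu < 2$ occurs. Each component of $X_U$ is covered by a congruence quotient for $\SL_1(D)$ whose level contains $\SL_1(D_2)$. So there is an automorphic representation of $\SL_1(D)$ that is trivial at $2$ and is the irreducible spherical principal series of parameter $\nu$ at infinity. It occurs in the restriction of an automorphic representation $\pi$ of $D^\times$ with unitary central character \cite{LS19}. Then $\pi_2$ is a character. Up to a unitary twist, $\pi_\infty$ is induced from $\Nrd^{\nu/2} \otimes \Nrd^{-\nu/2}$.

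By \cite{BR10}, there is a discrete automorphic representation $\Pi$ of $\GL_4$ whose local components transfer to $\pm\pi_v$ on Grothendieck groups. This transfer applies the Jacquet-Langlands correspondence to the inducing data of a standard module, and gives $0$ when the Levi does not come from $D_v^\times$.

It follows that $\Pi_2$ has the cuspidal support of a unitary twist of $\St_4$, which contains the exponent $3/2$. By \cite{MW89}, $\Pi$ is cuspidal, a character, or of the form $\tau[2]$ with $\tau$ cuspidal on $\GL_2$. It is not a character because $\nu \neq 2$. The exponents of $\tau_2[2]$ are at most $1$. So $\Pi$ is cuspidal.

By (L5), $\Pi_\infty$ is then a standard module. Since it transfers to $\pi_\infty$, it is induced from two discrete series of $\GL_2(\R)$ twisted by $|\det|^{\pm \nu/2}$. This contradicts temperedness, proving the second claim.

For the first, the exterior square of the parameter of $\Pi_\infty$ contains a character with real exponent $\nu$. By \cite{Kim03}, $\wedge^2 \Pi$ is an isobaric sum of unitary cuspidal representations and has the expected component at infinity. So (L5) gives $\nu < 1/2$.
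\end{proof}

\section{Passing to Higher Dimensions}\label{higher}
Now let $V$ be of the second type with rank $m \geq 3$, and let $G = \SO(V)$.

\subsection{Cores}
\begin{dfn}
A \emph{core} of $V$ is a non-degenerate rank $3$ submodule $W$ that has signature $(5,1)$ at $v_0$ and is anisotropic at every $v \in S$. We view $H = \SO(W)$ as the subgroup of $G$ acting trivially on $W^\perp$. A level $K = \prod_v K_v$ is \emph{adapted} to $W$ if $K_v \supseteq H(F_v)$ for all $v \in S$.
\end{dfn}
Adapted levels exist because the compact group $H(F_v)$ stabilizes a lattice in $V_v$. If $K$ is adapted, then so is $K(\n)$ for all $\n$ prime to $S$.

\begin{lem}\label{cores}
If $m \geq 5$, then $V$ has a core. In addition, for every $m \geq 3$, each $W$ as in section \ref{five} is a core of some $V$ of rank $m$.
\end{lem}

\begin{proof}
Let $v \in S$. Skew-Hermitian spaces over the division algebra $B_v$ are classified by their rank and signed discriminant. Every discriminant occurs in each rank $\geq 2$, and the rank $3$ space of trivial discriminant is anisotropic \cite[ch. 10, thm 3.6]{Sch85}. When $m - 3 \geq 2$, it follows that $V_v$ is the orthogonal sum of this anisotropic space and another space.

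Choose a basis of the anisotropic summand at each $v \in S$. At $v_0$, choose a basis of a rank $3$ submodule of signature $(5,1)$. The isometry class of a non-degenerate span is locally constant in the spanning vectors. Weak approximation in $V^3$ therefore produces a core.

For the second claim, choose by weak approximation a pure quaternion $b \in B$ such that $\langle b \rangle$ is definite at all real places. Replacing the local choices by their negatives if necessary, we can arrange that $W \perp \langle b \rangle^{m-3}$ has the signatures required in section \ref{types}.
\end{proof}

\subsection{Restriction at Fixed Level}
\begin{prop}\label{restrict}
Let $K$ be adapted to a core $W$. Then every real parameter $\nu \neq \rho$ of $\Gamma_K \bs \HH^n$ satisfies $\nu \leq \rho - 3/2$. Equivalently,
\[
\lambda_1(\Gamma_K) \geq \frac{6n-15}{4}.
\]
\end{prop}

\begin{proof}
\underline{Set-up:} Let $G^0 = G(F_{v_0})^0$. Let $X$ be the quotient of $[G]$ by $K$ and by the compact real factors. It is a finite union of $G^0$-orbits, and the orbit of the identity is $X^0 = \Gamma_K \bs G^0$. Choose the base point and the axis of $a_t$ inside the copy of $\HH^5$ determined by $W$, so that $a_t \in H(F_{v_0})^0$.

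Let $\varphi$ be a real-valued eigenfunction with parameter $0 < \nu < \rho$. Regard it as a function on $X^0$ with mean square $1$, and extend it by $0$ to $X$.

\underline{Equidistribution:} Choose a finite place $w \notin S$ where $G$ is isotropic. Let $G_w^+$ be the image of $\Spin(V)(F_w)$ in $G(F_w)$, and let $g_j \in G_w^+$ leave every compact set. For a continuous function $u$ on $X$, define
\[
T_j u(x) = \int_{K_w} u(x k g_j) \, dk, \qquad \vol(K_w) = 1.
\]
Let $Pu$ be the function whose value on each $G^0$-orbit is the mean of $u$ there. We claim that $T_j u \to Pu$ uniformly.

By strong approximation, the $G_w^+$-invariant vectors and the $G^0$-invariant vectors in $L^2([G])$ are the same, both being the $\Spin(V)(\A)$-invariant vectors. The Howe-Moore theorem \cite{HM79} then gives $T_j u \to Pu$ weakly in $L^2$. The operators $T_j$ commute with $G^0$ and do not increase the supremum norm, so the $T_j u$ are bounded and equicontinuous. The claim follows from Arzel\`a-Ascoli.

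Apply this to $u_t(x) = \varphi(x a_t) \varphi(x)$. Here $Pu_t$ is $\Phi^n_\nu(t)$ on $X^0$ and $0$ elsewhere. Let $\beta > 0$ be the measure of the open subset of $[H]$ that maps into $X^0$. Then
\begin{equation}\label{limit}
\lim_{j \to \infty} \int_{[H]} T_j u_t(y) \, dy = \beta\, \Phi^n_\nu(t).
\end{equation}

\underline{Using the gap for $H$:} For $k \in K_w$, define a function on $[H]$ by $\varphi_{j,k}(y) = \varphi(y k g_j)$. Then
\begin{equation}\label{unfold}
\int_{[H]} T_j u_t(y) \, dy = \int_{K_w} \langle a_t \varphi_{j,k}, \varphi_{j,k} \rangle \, dk.
\end{equation}
The function $\varphi_{j,k}$ is invariant under $U_\infty$ and under
\[
U = H(\A^\infty) \cap (k g_j) K (k g_j)^{-1}.
\]
The element $k g_j$ is trivial on $S$ and $K$ is adapted, so $U_v = H(F_v)$ for $v \in S$. Proposition \ref{gapfive} therefore applies to $X_U$.

Let $b_{j,k}$ be the squared norm of the projection of $\varphi_{j,k}$ to the locally constant functions on $X_U$. Expanding in eigenfunctions,
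\[
\left| \langle a_t \varphi_{j,k}, \varphi_{j,k} \rangle - b_{j,k} \right| \leq \Phi^5_{1/2}(t) \|\varphi_{j,k}\|^2.
\]
The numbers $\int b_{j,k} \, dk$ are bounded by $\|\varphi\|_\infty^2$, so a subsequence converges to some $b$ that does not depend on $t$. Integrate the inequality over $k$. Using \eqref{limit} and \eqref{unfold} at both $t$ and $0$, we get
\[
\left| \beta\, \Phi^n_\nu(t) - b \right| \leq \beta\, \Phi^5_{1/2}(t).
\]

Both spherical functions tend to $0$ as $t \to \infty$, so $b = 0$. Comparing their rates of decay gives $e^{(\nu - \rho)t} \ll e^{-3t/2}$, that is, $\nu \leq \rho - 3/2$. Finally, $\rho^2 - (\rho - 3/2)^2 = (6n-15)/4$.
\end{proof}

\section{The Upper Bound}\label{upper}
Let $V$ be of either type. Set $k = 1$ for the first type and $k=2$ for the second. Choose a non-degenerate $V' \subset V$ of corank $1$ with signature $(n-k,1)$ at $v_0$. It determines a totally geodesic subspace $Y \subset \HH^n$ of codimension $k$.

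Fix $K$ and $L$, and write $\Gamma = \Gamma_K$. The stabilizer $\Gamma_Y$ of $Y$ in $\Gamma$ is the stabilizer of $V'$. It acts cocompactly on $Y$ because $\SO(V')$ is anisotropic.

\subsection{Collars}
\begin{lem}\label{collar}
Fix $R > 0$. For all but finitely many $\n$, the quotient of the $R$-neighborhood of $Y$ by $\Gamma_Y \cap \Gamma(\n)$ embeds in $\Gamma(\n) \bs \HH^n$.
\end{lem}

\begin{proof}
By cocompactness, the $\gamma \in \Gamma \setminus \Gamma_Y$ with $d(Y, \gamma Y) \leq 2R$ form finitely many double cosets $\Gamma_Y \gamma_i \Gamma_Y$. We need to show that each of these meets only finitely many $\Gamma(\n)$.

Let $L' = L \cap V'$ and choose $x \in L'$ with $\gamma_i x \notin V'$. If the double coset meets the normal subgroup $\Gamma(\n)$, then $\gamma_i \in \Gamma_Y \Gamma(\n)$. So $\gamma_i x \in L' + \n L$. The image of $\gamma_i x$ in the finitely generated torsion-free module $L/L'$ is non-zero, so it lies in $\n(L/L')$ for only finitely many $\n$.
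\end{proof}

\subsection{A Test Function}
\begin{prop}\label{upperbound}
If $n > 2k+1$, then
\[
\limsup_{N\n \to \infty} \lambda_1(\Gamma(\n)) \leq k(n-1-k).
\]
\end{prop}

\begin{proof}
Let $r$ be the distance to $Y$. In the normal direction, the volume form is proportional to $(\sinh r)^{k-1} (\cosh r)^{n-k} \, dr$. The positive Laplacian acts on functions of $r$ by
\[
\Delta u = -u'' - \big((k-1) \coth r + (n-k) \tanh r\big) u'.
\]
For $u = (\cosh r)^{-s}$, this gives
\[
\Delta u = \big(sk - s(s+1+k-n) \tanh^2 r\big) u.
\]
With $s = n-1-k$, we get an eigenfunction of eigenvalue $k(n-1-k)$. Our assumption says that $2s > n-1$, so $u$ and $u'$ are square integrable for the measure above. Given $\epsilon > 0$, we can therefore cut $u$ off to a function $u_0$ supported in some interval $[0,r_0]$ with Rayleigh quotient at most $k(n-1-k) + \epsilon$.

Let $R > r_0$. By lemma \ref{collar}, $u_0$ defines a function on $M = \Gamma(\n) \bs \HH^n$ with the same Rayleigh quotient for all but finitely many $\n$. Its support takes up a proportion of $M$ that is at most the ratio $\delta$ of the volumes of the $r_0$- and $R$-neighborhoods. By Cauchy-Schwarz, subtracting the mean of $u_0$ multiplies its squared norm by at least $1 - \delta$. So
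\[
\lambda_1(M) \leq \frac{k(n-1-k) + \epsilon}{1-\delta}.
\]
Now let $R \to \infty$, so that $\delta \to 0$, and then let $\epsilon \to 0$.
\end{proof}

\section{Final Computation}
\subsection{The Optimal Gap}
\begin{thm}\label{main}
Let $V$ be as in section \ref{types}.
\begin{enumerate}
\item
If $V$ is of the first type, then for every $K$ we have $\lambda_1(\Gamma_K(\n)) = n-2$ for all but finitely many $\n$.
\item
If $V$ is of the second type and $n \geq 7$, then for every $K$ we have $\lambda_1(\Gamma_K(\n)) \leq 2n-6$ for all but finitely many $\n$.
\item
Let $V$ be of the second type with $n \geq 7$. Assume that $V$ has a core, which is automatic for $n \geq 9$. Then for every level $K$ adapted to the core,
\[
\lambda_1(\Gamma_K) \geq 2n-6.
\]
Moreover, $\lambda_1(\Gamma_K(\n)) = 2n-6$ for all but finitely many $\n$ prime to $S$.
\end{enumerate}
\end{thm}

\begin{proof}
In (1) and (2), we have $\rho - k \geq 1/2 > \theta$. So $k(n-1-k)$ is an isolated point of the set of eigenvalues allowed by theorem \ref{BC}. Proposition \ref{upperbound} then gives $\lambda_1(\Gamma_K(\n)) \leq k(n-1-k)$ for all but finitely many $\n$. This proves (2). It also proves (1), because $n-2$ is the smallest positive eigenvalue allowed.

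For (3), a core exists when $n \geq 9$ by lemma \ref{cores}. Let $\nu \neq \rho$ be a real parameter of $\Gamma_K \bs \HH^n$. Proposition \ref{restrict} shows that $\nu \neq \rho - 1$. Since $\rho - 2 \geq 1 > \theta$, theorem \ref{BC} leaves only $\nu \leq \rho - 2$. Therefore
\[
\lambda_1(\Gamma_K) \geq \rho^2 - (\rho-2)^2 = 2n-6.
\]
The last claim follows from applying this to $K(\n)$ and using (2).
\end{proof}

\begin{note}
Parts (1) and (2) are what one expects from \cite{BLS92} and \cite{BC13}. They are included to show that (3) cannot be improved. Together, the three parts find the largest gap that occurs infinitely often in a principal congruence tower, for every closed arithmetic commensurability class with $n \geq 8$. It is $n-2$ for the first type and $2n-6$ for the second.
\end{note}

\section{Corollaries}
\subsection{Bounds for \texorpdfstring{$\Lambda_n$}{the Asymptotic Gap}}
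\begin{cor}\label{manifolds}
For every odd $n \geq 5$, there is a sequence of closed hyperbolic $n$-manifolds $M_i$ with injectivity radius going to infinity such that:
\begin{enumerate}
\item
If $n \geq 7$, then $\lambda_1(M_i) = 2n-6$.
\item
If $n = 5$, then $\lambda_1(M_i) > 15/4$.
\item
If $n=5$ and the Ramanujan conjecture holds at infinity for $\GL_4/\Q$, then $\lambda_1(M_i) \geq 4$ and so $\Lambda_5 = 4$.
\end{enumerate}
\end{cor}

\begin{proof}
Take the space $W$ of section \ref{second}. By lemma \ref{cores}, it is a core of some $V$ of rank $(n+1)/2$. Choose an adapted $K$ and let $M_i = \Gamma_K(5^i) \bs \HH^n$ for large $i$. Part (1) is theorem \ref{main}. When $n = 5$ we have $V = W$, and $M_i$ is a component of some $X_U$. Parts (2) and (3) then follow from proposition \ref{overQ} and the bound $\Lambda_5 \leq 4$.
\end{proof}

For these manifolds, the proof of proposition \ref{restrict} only needs proposition \ref{overQ}. This justifies the earlier claim that $\Lambda_n \geq (6n-15)/4$ does not depend on \cite{Art13}.

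\subsection{Diameters}
\begin{cor}
For odd $n \geq 7$, the manifolds of corollary \ref{manifolds} satisfy
\[
\diam(M_i) \leq \tfrac12 \log \vol(M_i) + O_n(1).
\]
\end{cor}

\begin{proof}
We may assume that the injectivity radius exceeds $1$. Let $A_t$ be the operator that averages over spheres of radius $t$. On functions of mean $0$, its norm is at most $\Phi^n_{\rho-2}(t) \leq C e^{-2t}$. If $u$ and $u'$ are the indicator functions of two unit balls, each of volume $\omega$, then
\[
\langle A_t u, u' \rangle \geq \frac{\omega^2}{\vol(M_i)} - C e^{-2t} \omega.
\]
This is positive for some $t = \frac12 \log \vol(M_i) + O_n(1)$. The two balls are then within distance $t$ of each other.
\end{proof}
The same argument with the gap $n-2$ gives the coefficient $1$ in place of $1/2$.

\end{document}
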